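# Plurigenera of Kähler degenerations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to\Delta$ be a proper family whose total space is bimeromorphic to a Kähler manifold. We prove that the sum of the $m$-th plurigenera of the components of the special fibre is at most the $m$-th plurigenus of a general fibre. Consequently, plurigenera are constant in such families when the fibres have canonical singularities. No positivity of the canonical class is assumed, and abundance is not used.

## 1. Introduction

### Known results

Tsuji [Ts] and Siu [Si] obtained the invariance of plurigenera for smooth projective families. This has since been extended in two directions.

*Singular fibres of algebraic families.* Nakayama [Na] derived the lower semicontinuity of plurigenera under degeneration from the minimal model conjectures. Takayama [Ta] proved it for algebraic families, together with invariance for fibres with canonical singularities. Rao–Tsai [RT] treated Moishezon families. Kollár [Ko] treated all flat deformations of a projective variety of general type with canonical singularities.

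*Smooth Kähler families.* Li–Păun–Wang–Zhou [LPWZ] proved invariance for smooth families with Kähler total space, and Liu–Wan [LW] proved the log smooth version. Hu–Liu [HL], using abundance, need only the fibres of the smooth family to be Kähler.

For Kähler degenerations, Chen–Rao–Wang [CRW] extend pluricanonical forms when the canonical bundle is relatively nef and is big on a component of the special fibre. Related partial results are in [HLR, FLR].

### New results

A *family of class $\mathcal C$* is a proper surjective map $f:X\to\Delta$ with connected fibres, with $X$ normal and irreducible, such that locally over $\Delta$ there is a proper bimeromorphic morphism from a Kähler manifold onto $X$. Projective, Moishezon and Kähler families are examples. The fibres need not be Kähler.

For an irreducible compact complex variety $Z$ with a line bundle $L$, put
$$P_m(Z,L)=h^0(\tilde Z,\,mK_{\tilde Z}+L),$$
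where $\tilde Z\to Z$ is any resolution. For trivial $L$ this is the plurigenus $P_m(Z)$.

In both theorems below, $f$ is of class $\mathcal C$ and $L$ is a line bundle on $X$ with a smooth semipositive metric, for example the trivial bundle.

**Theorem 1.** *Let $Z_1,\dots,Z_N$ be the irreducible components of $X_0$, with their reduced structures. Then for all small $t\ne0$ and all $m\ge1$,*
$$\sum_{i=1}^N P_m(Z_i,L)\le P_m(X_t,L).$$

**Theorem 2.** *If $X_0$ has canonical singularities, then $P_m(X_t,L)=P_m(X_0,L)$ for all small $t$ and all $m\geq1$. If all fibres have canonical singularities, these numbers are therefore constant on $\Delta$.*

In particular $\kappa(Z_i)\le\kappa(X_t)$. If $\kappa(X_t)=0$, at most one component of $X_0$ has nonnegative Kodaira dimension.

These theorems contain the invariance theorems of [Ts] and [LPWZ] and the two theorems of Takayama mentioned above. To my knowledge they are new already for trivial $L$. They cover arbitrary Kähler degenerations, Kähler families with canonical singularities, and smooth families of class $\mathcal C$ whose fibres are neither Kähler nor Moishezon. The results of [LW, HL] require smooth Kähler fibres. They do allow a boundary, and [HL] allows total spaces outside class $\mathcal C$; we do not treat those variants.

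### Method

As in [DNWZ, LPWZ], we take a limit of fibrewise twisted Kähler–Einstein metrics. In a degeneration, their normalized mass could escape from a given component of the special fibre, making the limit infinite there. We exclude this in three steps.

1. We run a minimal model program near the special fibre (§3). The results of Hacon–Xie [HX] that we use concern compact spaces, so we apply them on components. The argument adapts Shokurov's special termination, the scaling of [BCHM], and the lifting of contractions in [Ko, DH].
2. We prove a Harnack inequality on the degenerating fibres (§4), in the spirit of Yang Li's estimates [Li].
3. We combine these to construct subsolutions with uniform constants (§5).

## 2. Conventions and quoted results

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The Bott–Chern group of a complex space $W$ is $H(W)=H^1(W,\mathcal{PH})$, where $\mathcal{PH}$ is the sheaf of real parts of holomorphic functions. A *contraction* is a proper morphism $g$ with $g_*\mathcal O=\mathcal O$. A *bimeromorphic contraction* is a bimeromorphic map that extracts no divisor. It is *$\alpha$-nonpositive* if, on a common resolution, $\alpha$ is the pullback of its pushforward plus an effective divisor exceptional over the target.

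We use the *negativity lemma* [KM2, 3.39]: if $q$ is proper bimeromorphic, $-E$ is $q$-nef and $q_*E\ge0$, then $E\ge0$ and its support is a union of fibres.

Statements (A)–(C) are special cases of results in two recent preprints.

**(A)** [HX, Theorem 1.4]. Let $V$ be a normal compact Kähler variety and $\alpha\in H(V)$ nef. Suppose $\nu^*\alpha=[K_{\hat V}+B+\beta]$ on a Kähler resolution $\nu:\hat V\to V$. Here $B$ has simple normal crossing (snc) support and coefficients $<1$, $\nu_*B\ge0$, and $\beta$ is a closed semipositive form with big class. Then $\alpha=g^*\gamma$ for a contraction $g:V\to T$ and a Kähler class $\gamma$.

**(B)** Termination with scaling [HX, Theorem 1.5]. Let $\hat V$ be a compact Kähler manifold, $B$ an snc divisor with coefficients in $[0,1)$, and $\beta$ as in (A). Suppose $A=[K_{\hat V}+B+\beta]$ is pseudoeffective, and let $\omega$ be a Kähler class. Then there is a single bimeromorphic contraction of $\hat V$ which, for all small $\lambda\geq0$, is $(A+\lambda\omega)$-nonpositive and makes $A+\lambda\omega$ nef.

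**(C)** [LPWZ, Theorem 1.3]. Let $X\to\Delta$ be a proper submersion of relative dimension $n$, and $\beta$ a Kähler form on $X$. Let $dV$ be a volume form on $X$, with induced curvature form $\theta_K\in c_1(K_X)$ and fibre measures $\mu_t=dV/(i\,dt\wedge d\bar t)$. Suppose $[\theta_K+\beta]$ is big on every fibre. Then its fibrewise volume $v$ is constant, and the full mass solutions of
$$\langle(\theta_K+\beta+dd^c\Phi)^n\rangle=v\,e^{\Phi}\mu_t\quad\text{on }X_t$$
define a $(\theta_K+\beta)$-psh function on $X$. (We have taken their two Kähler forms equal and changed the reference volume form.)

**(D)** Two results hold for projective morphisms of complex spaces. The first is Kawamata–Viehweg vanishing: higher direct images of a line bundle $K+\Gamma+M$ vanish if $\Gamma$ is klt and $M$ is relatively nef and big [Na, 3.7], [Fn, §5]. Second, a klt $\mathbb Q$-pair with $K+\Gamma$ relatively big has a locally finitely generated relative log canonical algebra, whose Proj is its log canonical model [Fn, Theorem 1.8].

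**(E1)** [Fk, Theorem 2]. Let $A\subset W$ be an effective Cartier divisor and $g:A\to A'$ a contraction. Suppose $\mathcal O_A(-A)$ is $g$-ample and $R^1g_*\mathcal O_A(-jA)=0$ for all $j>0$. Then $g$ extends to a blowing down of $W$ which is an isomorphism outside $A$.

**(E2)** [KM1, 11.4]. Let $W\to\Delta$ be flat and proper. A contraction $g$ of $W_0$ with $R^1g_*\mathcal O=0$ extends to a contraction of $W$ over a smaller disc.

**(F)** [CDM, Theorem 1.1]. Let $X$ be a Kähler manifold with a proper surjection $t:X\to\Delta$. Let $M$ have a semipositive singular metric with multiplier ideal $\mathcal I$. Then every section of $(K_X+M)\otimes\mathcal I/t\mathcal I$ lifts to a section of $(K_X+M)\otimes\mathcal I$.

**Setting for §§3–5.** The total space $X$ is a Kähler manifold. The map $f$ has connected fibres of dimension $n\ge1$ and is smooth over $\Delta^*$. The divisor
$$S=\operatorname{div}(t)=S_0+\dots+S_r$$
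is reduced and snc. We write $K=K_X$ and $S'=S-S_0$. The class of $S$ is zero.

## 3. A minimal model program near the special fibre

In this section we shrink $\Delta$ freely.

Call a Kähler form $\beta$ *generic* if
$$[\beta]=\beta_*+eK+\sum e_iS_i,$$
where $\beta_*\in H(X)$ has its degrees on curves of $S$ in a field $\Bbbk\subset\mathbb R$, and $1,e,e_0,\dots,e_r$ are linearly independent over $\Bbbk$. The degrees of any class generate a countable field, so every Kähler form has arbitrarily small generic perturbations. Fix a generic $\beta$.

Consider a bimeromorphic contraction $X\dashrightarrow W$ over $\Delta$ that does not contract $S_0$, with $W$ normal and proper over $\Delta$. We write $p:Y\to X$ and $q:Y\to W$ for a sufficiently high common log resolution, projective over $W$. Let $\hat S_i\subset Y$ be the strict transform of $S_i$. We call $W$ a *model* if:

- $K_W$ and the pushforwards $S_{i,W}$ are $\mathbb Q$-Cartier;
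- there is $\beta_{*,W}\in H(W)$, with degrees in $\Bbbk$ on curves of $W_0$, such that $p^*\beta_*-q^*\beta_{*,W}$ is the class of a $q$-exceptional divisor.

For a real combination $\xi$ of $\beta_*,K,S_i$ we then have
$$p^*\xi=q^*\xi_W+[E_W(\xi)],$$
where $E_W(\xi)$ is $q$-exceptional. By negativity it is unique, hence linear in $\xi$.

**Proposition 3.1.** *Suppose $K_{S_0}+\beta|_{S_0}$ is big. There are models $W'$ and $W$, with maps $q',q$ from a common resolution, such that:*

1. *$(K+\beta)_{W'}$ is Kähler. The divisor $E(\beta):=E_{W'}(K+\beta)$ is effective and contains $\hat S_i$ whenever $S_i$ is contracted in $W'$.*
2. *$p^*(K+\beta)=q^*\alpha+[R]$, where $\alpha$ is Kähler on $W$, $R\ge E(\beta)+\frac12q'^*S'_{W'}$, and $\hat S_0\not\subset\operatorname{Supp}R$.*
3. *$S_{0,W}$ is normal, and the pushforward of $(p^*S'-R)|_{\hat S_0}$ to it is effective.*

### 3.1. Two programs

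We run two programs, each along a path $\alpha_\tau=\alpha_0+\tau D$ up to $\tau=\tau_*$.

| Program | $\alpha_0$ | $D$ | $\tau_*$ | Initial model | Active components |
|---|---|---|---|---|---|
| I | $\beta$ | $K$ | $1$ | $X$ | all uncontracted $S_i$ |
| II | $K+\beta$ | $S_0$ | $1/2$ | output of I | $S_0$ only |

For active $S_i$ and $0<\tau\le2\tau_*$, write
$$\alpha_\tau=a(K+B+\beta'),\qquad B=S_i+b(S-S_i),$$
with $\beta'$ Kähler on $X$, as follows. In I, take $a=\tau$, $b=1-\eta$ and $\beta'=\beta/\tau+\eta(S-S_i)$, for a fixed small $\eta>0$. In II, take $a=1$, $b=1-\tau$ and $\beta'=\beta$.

For a model $W$, put $B_Y=p^*B-K_{Y/X}-E_W(\alpha_\tau)/a$. Then
$$K_Y+B_Y+p^*\beta'=q^*\alpha_{\tau,W}/a,\qquad q_*B_Y=B_W.\tag{1}$$
Write $\hat S=\hat S_i$ and $B_{\hat S}=(B_Y-\hat S)|_{\hat S}$.

We construct models $W^j$ and numbers $0=\tau_0<\tau_1<\cdots<\tau_*$ satisfying:

- **(H1)** $\alpha_\tau$ is Kähler on $W^j$ for $\tau$ slightly larger than $\tau_j$.
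- **(H2)** For $\tau_j<\tau\le2\tau_*$, each active component and each $Y$, the coefficients of $B_Y-\hat S$ are $<1$.

Both hold at the start of I. We check them at the start of II in §3.4.

**Lemma 3.2.** *Suppose (H2) holds on $W$ at $\tau$, and let $V=S_{i,W}$ be active.*

*(a) $V$ is normal and $q_*B_{\hat S}\ge0$. If a prime divisor $P\subset V$ has coefficient at most $1-\delta$ in $q_*B_{\hat S}$, then $D_W$ has Cartier index at most $1/\delta$ at a general point of $P$.*

*(b) Let $g:V\to T$ be a projective contraction with $\alpha_\tau$ numerically $g$-trivial. Let $G$ be a nonnegative integral combination of the $S_{l,W}$ with $-G$ $g$-nef. Then*
$$R^1g_*\big(\mathcal O_W(-G)/\mathcal O_W(-G-V)\big)=0.$$

*(c) If $h:W\to Z$ is projective bimeromorphic and $\alpha_\tau$ is numerically $h$-trivial, then $R^1h_*\mathcal O_W(-V)=0$.*

*Proof.* Put $\Theta=q^*G+B_Y-\hat S$ and $N=-\lfloor\Theta\rfloor$. By (H2), $\lfloor\Theta\rfloor\le\lceil q^*G\rceil$, with equality on nonexceptional divisors. Hence
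$$q_*\mathcal O(N)=\mathcal O(-G),\qquad q_*\mathcal O(N-\hat S)=\mathcal O(-G-V).$$
By (1), $N-\hat S=K_Y+\{\Theta\}+M$, where the $\mathbb R$-line bundle $M$ has class $p^*\beta'-q^*(\alpha_\tau/a+G)$. Vanishing over $W$ gives
$$\mathcal O(-G)/\mathcal O(-G-V)=q_*\mathcal O_{\hat S}(N).\tag{2}$$
In (b), $M|_{\hat S}$ is nef and big over $T$, so vanishing and the Leray sequence give the claim. Part (c) follows in the same way from vanishing over $Z$, with $G=0$.

For $G=0$ we have $N\ge0$, so (2) shows $\mathcal O_V=q_*\mathcal O_{\hat S}$. Thus $V$ is normal. The divisor $B_Y$ is the usual crepant boundary of $(W,B_W)$ plus $-E_W(\beta')$, and $-E_W(\beta')\geq0$ by negativity. So $(W,V)$ is plt, and $q_*B_{\hat S}$ is at least its different. That different has coefficient $1-1/d$ along $P$, where $d$ is the order of the transversal cyclic quotient singularity [Sh, 3.9]. This proves (a). ∎

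### 3.2. One step

Let $W=W^j$, and let $\tau_{j+1}$ be the supremum of the $\tau$ for which $\alpha_{\tau,W}$ is Kähler. If $\tau_{j+1}>\tau_*$, stop. Otherwise put $\alpha=\alpha_{\tau_{j+1},W}$. This class is not Kähler, since being Kähler is an open condition.

**Contractions of the components.** By Lemma 3.2(a) and (A), each active $V_i=S_{i,W}$ has a contraction $g_i:V_i\to T_i$ with $\alpha|_{V_i}=g_i^*\gamma_i$ and $\gamma_i$ Kähler. The class $\alpha-\epsilon D_W$ is Kähler for small $\epsilon>0$, so $-D_W$ is $g_i$-ample.

The map $g_0$ is bimeromorphic. Otherwise, take a general complete intersection curve $C$ in a general fibre. It lies in the locus where $\hat S_0\to V_0$ is an isomorphism. The class $K_{\hat S_0}+p^*\beta'$ is big by hypothesis, and $B_{\hat S_0}\cdot C\ge0$. Then (1) gives $\alpha\cdot C>0$, a contradiction.

**A Kähler criterion.** Let $h:W\to Z$ be a contraction over $\Delta$ with $\alpha=h^*\alpha_Z$. In II, assume that all positive-dimensional fibres lie in $V_0$. We claim:

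$(*)$ *If $\alpha_Z$ is Kähler on $h(V_i)$ for each active $i$, then $\alpha_Z$ is Kähler.*

A class that is Kähler on a compact analytic subset is Kähler near it (Richberg's argument; see [De1]). Suppose $u,u'$ are Kähler potentials near two such subsets $T,T'$. Take a quasi-psh function $\lambda$ with logarithmic poles along $T'$. For small $\epsilon$ and large $C$, the regularized maximum of $u+\epsilon\lambda$ and $u'-C$ is a Kähler potential near $T\cup T'$. This proves $(*)$ in I.

In II, the decomposition $\alpha=(\alpha-\epsilon V_0)+\epsilon[V_0]$ gives a Kähler potential on $Z\setminus h(V_0)$ that tends to $-\infty$ along $h(V_0)$. Take its regularized maximum with $u-C$, where $u$ is a Kähler potential near $h(V_0)$. This proves $(*)$.

Taking $h=\mathrm{id}$ shows that some $g_i$ is not an isomorphism. So there are curves $C\subset W_0$ with $\alpha\cdot C=0$. All of them satisfy $D_W\cdot C<0$.

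**Use of genericity.** For such a curve put $\rho(\xi)=(\xi_W\cdot C)/(D_W\cdot C)$. Then
$$-\tau_{j+1}=\rho(\alpha_0)\in\Bbbk+e\rho(K)+\sum e_i\rho(S_i),$$
and $\rho(K),\rho(S_i)$ are rational. By linear independence, $\rho$ does not depend on $C$. Since $\rho(D)=1$, we also get $\tau_{j+1}\notin\Bbbk$. Hence $\tau_{j+1}<\tau_*$.

**Contraction of $W$.** Since $\sum V_i\cdot C=0$, there are two cases.

*Case 1: $V_i\cdot C<0$ for some active $i$.* This is always the case in II. All $\alpha$-trivial curves of $W_0$ then lie in $V_i$, and $-V_i$ is $g_i$-ample. Choose $d$ with $A=dV_i$ Cartier. Let $g=g_i$, viewed as a continuous map from $A$ to $T=T_i$. Lemma 3.2(b) applies to $G=lV_i$ for every $l\ge0$. Thus $g_*\mathcal O_A\to\mathcal O_{T_i}$ is surjective, and $R^1g_*\mathcal O_A(-lA)=0$ for all $l\geq0$.

*Case 2: we are in I and $V_i\cdot C=0$ for all $i$.* A fibre of $g_i$ is connected and projective. So it is either disjoint from $V_l$ or contained in it, and in the latter case it is also a fibre of $g_l$. These fibres partition $A=W_0$ and define a Hausdorff quotient $g:A\to T$. Filter $\mathcal O_A$ by the ideals of partial sums of the $V_l$, in any order. Lemma 3.2(b) shows that $R^1g_*\mathcal O_A=0$ and that each map $g_*\mathcal O_A\to\mathcal O_{T_i}$ is surjective.

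In both cases $(T,g_*\mathcal O_A)$ is a complex space. Indeed, lift to $A$ the coordinates of local embeddings of the $T_i$ through a given point of $T$. This gives a holomorphic map to some $\mathbb C^N$, defined near the corresponding fibre, whose fibres are finite unions of $g$-fibres. After shrinking it is proper over an open set, and its Stein factorization is a chart for $T$.

Now (E1) in Case 1, or (E2) in Case 2, gives a contraction $h:W\to Z$. After Stein factorization, $Z$ is normal. In $W_0$ it contracts exactly the $\alpha$-trivial curves. The divisor $-D_W$ is $h$-ample. Since $g_0$ is bimeromorphic, $h$ is bimeromorphic and does not contract $V_0$. The real cohomology class of $\alpha$ vanishes on each fibre over $Z_0$, hence on nearby fibres. So $\alpha$ is numerically $h$-trivial.

**The next model.** For small $\epsilon>0$, the divisor $B_Y-\epsilon\operatorname{div}(t)$ has coefficients $<1$ and effective pushforward to $W$. By (1), $-(K_Y+B_Y-\epsilon\operatorname{div}(t))$ is nef and big over $Z$. Locally over $Z$, write it as a general ample divisor plus a small effective divisor, and push forward. After a rational perturbation we obtain a klt pair $(W,\Gamma)$ with $K_W+\Gamma\sim_{\mathbb Q}0$. In particular $R^lh_*\mathcal O_W=0$ for $l>0$.

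Locally over $Z$, $D_W$ is $\mathbb Q$-linearly equivalent to an effective divisor, a small multiple of which can be added to $\Gamma$. So by (D),
$$W^+=\operatorname{Proj}_Z\bigoplus_{l\ge0}h_*\mathcal O(lD_W)\xrightarrow{\ h^+\ }Z$$
exists. The map $W\dashrightarrow W^+$ is a bimeromorphic contraction, and $D_{W^+}$ is $h^+$-ample. The divisor
$$F_{j+1}=q^*D_W-(q^+)^*D_{W^+}$$
is $q^+$-exceptional and anti-nef over $Z$. By negativity it is effective, and its support is the full preimage of $h(\operatorname{Exc}h)$.

Every $\mathbb Q$-line bundle or Bott–Chern class of degree zero on the contracted curves of $W_0$ descends to $Z$. Indeed, the vanishing of $R^lh_*\mathcal O$ gives
$$R^1h_*\mathcal O^*=R^2h_*\mathbb Z,\qquad R^1h_*\mathcal{PH}=R^2h_*\mathbb R,\qquad h_*\mathcal{PH}=\mathcal{PH}.$$
So $H^2$ of each fibre is generated by line bundles. Numerically trivial line bundles on a projective scheme have torsion Chern class. The claim now follows from the Leray sequence.

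Apply this to $\xi_W-\rho(\xi)D_W$. We find that $W^{j+1}:=W^+$ is a model and that
$$E_{W^+}(\xi)=E_W(\xi)+\rho(\xi)F_{j+1},\qquad \rho(\alpha_\tau)=\tau-\tau_{j+1}.\tag{3}$$
The degrees of $\beta_*$ remain in $\Bbbk$, because $\rho(\beta_*)\in\Bbbk$ and every curve of $Z_0$ is dominated by a curve of $W_0$. Formula (3) gives (H2).

Finally, write $\alpha=h^*\alpha_Z$. By Lemma 3.2(c), $V_i\to h(V_i)$ is a contraction for each active $i$, so it equals $g_i$. Since $R^1g_{i*}\mathcal O=0$, we have $g_{i*}\mathcal{PH}=\mathcal{PH}$, and $g_i^*$ is injective on $H(T_i)$. Thus $\alpha_Z|_{T_i}=\gamma_i$, and $\alpha_Z$ is Kähler by $(*)$. Now (H1) follows from
$$\alpha_{\tau,W^+}=(h^+)^*\alpha_Z+(\tau-\tau_{j+1})D_{W^+}.$$

### 3.3. Termination

Suppose a program is infinite, and let $\tau_j\uparrow\tau_\infty\le\tau_*$. Then some active $S_i$ is never contracted and satisfies $F_j|_{\hat S}\ne0$ for infinitely many $j$. Put $V^j=S_{i,W^j}$. We compare divisors by their coefficients on common resolutions.

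Let $B^j$ be the divisor $B_{\hat S}$ for $W^j$ at the parameter $2\tau_*$. By (3),
$$B^j=B^0-a^{-1}\sum_{l\le j}(2\tau_*-\tau_l)F_l|_{\hat S}.\tag{4}$$
The pair $(\hat S,B^0)$ is sub-klt. So its coefficients on all higher models are at most $1-\delta$ for some $\delta>0$, and only finitely many are positive [KM2, 2.36].

Call $(P,j)$ *bad* if $P$ is a prime divisor on $V^j$ that occurs in $F_j|_{\hat S}$. Its coefficient in $B^j$ is nonnegative by Lemma 3.2(a). Hence its coefficient in $B^0$ is positive, and only finitely many $P$ occur.

For a fixed $P$, consider its coefficient in $\sum_{l\le j}F_l|_{\hat S}$ as $j$ runs through the bad indices. This coefficient is strictly increasing, and it is bounded by (4). It also has bounded denominator. Indeed, $\sum_{l\le j}F_l$ is the difference of the pullbacks of $D_{W^0}$ and $D_{W^j}$, and the latter has index at most $1/\delta$ along $P$. So there are finitely many bad pairs.

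Choose $J$ beyond all bad indices, and put $V=V^J$. The $j$-th step is an isomorphism away from $F_j$. Therefore, for $j\ge J$ and $\tau\in[\tau_j,\tau_{j+1}]$, the map $V\dashrightarrow V^j$ is an $\alpha_\tau$-nonpositive bimeromorphic contraction with nef image. Let $P_\tau$ be the pullback of that nef class to a common resolution. At $\tau_j$, the slope of $P_\tau$ changes by $-[F_j|_{\hat S}]$, which is nonzero infinitely often. We obtain a contradiction by showing that $P_\tau$ is affine near $\tau_\infty$.

Take a high log resolution $\nu:\hat V\to V$ with an effective exceptional divisor $\Gamma$ such that $-\Gamma$ is $\nu$-ample. Restrict (1) at $\tau_\infty$ to $\hat S$ and pull it back crepantly to $\hat V$. Replace the boundary by its positive part plus $\epsilon\Gamma$. This gives a class as in (B):
$$A=\nu^*\alpha_{\tau_\infty}/a+N,\qquad N\ge\epsilon\Gamma\ \text{ exceptional}.$$
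It is pseudoeffective, because $\alpha_\tau|_V$ is pseudoeffective for $\tau_J<\tau<\tau_\infty$.

Fix $\tau'\in(\tau_J,\tau_{J+1})$ and a Kähler class $\omega=\nu^*\alpha_{\tau'}-\epsilon'\Gamma$. For small $\lambda>0$,
$$A+\lambda\omega=(a^{-1}+\lambda)\,\nu^*\alpha_\tau+(\text{effective exceptional}),\qquad \tau=\frac{a^{-1}\tau_\infty+\lambda\tau'}{a^{-1}+\lambda}.$$
Two nonpositive bimeromorphic contractions with nef images give the same nef class on a common resolution, by negativity applied twice. Comparing $\hat V\dashrightarrow V^j$ with the map in (B), we find that $(a^{-1}+\lambda)P_\tau$ is affine in $\lambda$. Hence $P_\tau$ is affine in $\tau$ near $\tau_\infty$, a contradiction.

### 3.4. Proof of Proposition 3.1

Program I ends with a model $W'$ on which $K+\beta$ is Kähler. By (3), $E(\beta)=\sum(1-\tau_j)F_j$. This proves part 1.

At the start of II, (H1) holds by openness, and
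$$B_Y=(p^*S-K_{Y/X})-E(\beta)-\tau q'^*S'_{W'}.$$
The first term has coefficients at most 1. Any divisor $Q\ne\hat S_0$ with coefficient 1 in it occurs in $p^*S'$. By (3), $p^*S'-q'^*S'_{W'}$ is supported on $E(\beta)$. So $Q$ occurs in $E(\beta)$ or in $q'^*S'_{W'}$, and (H2) holds.

Let $W$ be the output of II. Put $\alpha=\alpha_{1/2,W}$ and
$$R=E_W(\alpha_{1/2})+\tfrac12p^*S'=E(\beta)+\tfrac12q'^*S'_{W'}+\sum_{\text{steps of II}}(\tfrac12-\tau_j)F_j.$$
This proves part 2. At $\tau=\frac12$ we have
$$(p^*S'-R)|_{\hat S_0}=B_{\hat S_0}+K_{\hat S_0/S_0},$$
so part 3 follows from Lemma 3.2(a). ∎

## 4. A Harnack inequality

Let $\sigma$ be the canonical section of $\mathcal O(S')$. Choose a smooth metric with $\ell:=\log|\sigma|^2\le0$. Put $S_i^\circ=S_i\setminus\bigcup_{l\ne i}S_l$. Near these sets, local product charts let us compare functions on different fibres.

**Lemma 4.1.** *Let $\Omega$ be a Kähler form on $X$. There are constants $C,\gamma>0$ such that, for small $t\ne0$, the functions $\chi\in\mathrm{PSH}(X_t,\Omega)$ can be normalized by additive constants so that:*

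1. *$\chi\le C(1-\ell)$ on $X_t$.*
2. *Every normalized sequence with $t\to0$ has a subsequence converging in $L^1_{\rm loc}(S_0^\circ)$, and its limit $\chi_0$ satisfies $\int_{S_0}e^{-\gamma\chi_0}\Omega^n\le C$.*

*Proof.* Cover $S$ by finitely many unit polydiscs, each inside a coordinate polydisc of radius 2. Choose the coordinates $(z_0,\dots,z_d,w)$ so that $t=c\,z_0\cdots z_d$ with $c$ constant, and $z_a$ defines $S_{i(a)}$. Include a chart with $d=1$ for each pair of components that meet.

Let $Q_i$ be the union, over all charts and all $a$ with $i(a)=i$, of the sets
$$\{|z_a|\le1,\ |z_b|=1\ (b\ne a),\ |w|\le1\}.$$
It is compact and meets no component other than $S_i$. Put $m_i=\sup_{Q_i\cap X_t}\chi$.

In a chart, add a local potential of $\Omega$ to $\chi$. Take its supremum over $X_t\cap\{\log|z_a|=x_a\text{ for all }a,\ |w|\le1\}$. The result $M(x)$ is convex on the simplex $\{x_a\le0,\ \sum x_a=\log|t/c|\}$. Comparing with the vertices gives
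$$\chi\le C+\sum_a\frac{\log|z_a|}{\log|t/c|}\,m_{i(a)}.\tag{5}$$

Put $\Lambda=\log(1/|t|)$. Suppose that $m_j\ge\max_i m_i-C_1\Lambda$. Then (5) gives
$$\chi-m_j\le C_2+C_2\sum_{i(a)\ne j}\log(1/|z_a|),\tag{6}$$
where $C_2$ depends only on $C_1$ and the fixed data. So the functions $\chi-m_j$ are locally uniformly bounded above near the connected manifold $S_j^\circ$, and they have supremum zero on $Q_j\cap X_t$. By the compactness theorem for psh functions, they are relatively compact in $L^1_{\rm loc}(S_j^\circ)$ as $t\to0$.

Let $S_l$ meet $S_j$. Use the chart $t=cz_0z_1$ in which $z_0$ defines $S_j$ and $z_1$ defines $S_l$, and view $M$ as a function of $x=\log|z_1|$. We have $M(0)\le m_j+C$. By the compactness just proved, $M(x)\ge m_j-C_3$ for some $x\in[-2,-1]$. Convexity then gives $M(\log|t/c|)\ge m_j-C_4\Lambda$. Hence $m_l\ge\max_i m_i-C_5\Lambda$.

Start from an index where $m_i$ is maximal. Since $S$ is connected, at most $r$ such steps give (6) for $j=0$, with a uniform constant. Normalizing by $m_0=0$ gives part 1 and the convergence in part 2.

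By part 1, $\chi_0+C\ell$ extends to a $C'\Omega$-psh function on $S_0$, with $C'$ uniform. Its supremum is uniformly bounded below, because $\sup_{Q_0\cap S_0}\chi_0\ge0$ by Hartogs' lemma. Since $\chi_0\ge\chi_0+C\ell$, the uniform Skoda estimate [Ti, Proposition 2.1] finishes the proof. ∎

## 5. The extension theorem

Let $L$ have a smooth metric with curvature $\theta_L\ge0$. We identify $K|_{S_0}$ with $K_{S_0}+S'|_{S_0}$ by means of $t$.

**Theorem 5.1.** *Let $s\in H^0(S_0,mK_{S_0}+L)$. After shrinking $\Delta$, there is $\tilde s\in H^0(X,mK+L)$ with $\tilde s|_{S_0}=s\sigma^m$ and $\tilde s|_{S'}=0$.*

Assume $s\ne0$. Shrink $\Delta$ once, so that all fixed data extend over a larger disc. Take $\theta_K$ and $\mu_t$ as in (C), from a volume form on all of $X$. Put
$$\theta=\theta_K+\theta_L/m,\qquad \varphi=\tfrac1m\log|s\sigma^m|^2\in\mathrm{PSH}(S_0,\theta).$$
Scale $s$ so that $\varphi\le\ell\le0$.

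Choose Kähler forms $\omega_1>\omega_2>\cdots\to0$ such that each $\beta_k=\theta_L/m+\omega_k$ is generic. Put $\theta_k=\theta+\omega_k$, and fix a Kähler form $\Omega\ge\theta_1$. Each class $K_{S_0}+\beta_k$ is big, so Proposition 3.1 gives divisors $R_k$.

Below, constants are **independent of $k$ and $t$**. Neighbourhoods of $S$ may depend on $k$.

### 5.1. Barriers

**Lemma 5.2.** *(a) There is $c>0$ such that every $R_k$ has coefficient at least $2c$ along every $\hat S_i$ with $i\ne0$.*

*(b) $R_k|_{\hat S_0}\le\frac1mp^*\operatorname{div}(s\sigma^m)$.*

*Proof.* (a) Since $\beta_k-\beta_{k+1}$ is Kähler, the divisor $E(\beta_{k+1})-E(\beta_k)$ is anti-nef over $W'_k$. Its pushforward there is effective, so it is effective. Thus the coefficient of $\hat S_i$ in $E(\beta_k)$ is nondecreasing in $k$, and its positive values are bounded away from zero. Whenever it is zero, $S_i$ survives in $W'_k$ and has coefficient at least $\frac12$ in $R_k$.

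(b) The right side minus the left side has class $(q^*\alpha-p^*\omega_k)|_{\hat S_0}$, so it is anti-nef over $S_{0,W}$. Its pushforward is effective by Proposition 3.1(3). Negativity applies. ∎

**Lemma 5.3.** *For every $k$ and $\delta\in(0,1)$ there are a $\theta_k$-psh function $\Psi$ near $S$, and $\psi\in\mathrm{PSH}(S_0,\Omega)$ with $\sup\psi=0$, such that*
$$\Psi\le c\ell+C,\qquad \Psi|_{S_0}\ge(1-\delta)\varphi+\delta\psi.$$
*The constant $C$ is also independent of $\delta$. The function $\Psi$ is smooth outside a proper analytic subset not containing $S_0$.*

*Proof.* Write $R=R_k$. Choose $Y$ so that $q^*\alpha-[F]$ contains a Kähler form $\omega_Y$, for some effective $q$-exceptional divisor $F$. Write
$$\omega_Y+[R+F]=p^*(\theta_k+dd^c\psi),\qquad \sup_{S_0}\psi=0.$$
The class $q^*\alpha-\delta[F]$ also contains a Kähler form $\kappa$. Write $\kappa+[R+\delta F]=p^*\theta_k+dd^c\rho$.

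Put $w=(1-\delta)\varphi+\delta\psi\le0$ on $S_0$. By Lemma 5.2(b), the current $p^*(\theta_k+dd^cw)$ dominates $[R+\delta F]|_{\hat S_0}$. So $w\circ p-\rho$ extends to a $\kappa$-psh function on $\hat S_0$. It is the decreasing limit of smooth strictly $\kappa$-psh functions $u_j$ [BK].

Each $u_j$ extends to a smooth $\kappa$-psh function near the whole fibre $Y_0$. To see this, first extend it to a Kähler potential near $\hat S_0$. Then take the regularized maximum with $\epsilon\log|\sigma_{\hat S_0}|^2+A$, where $\sigma_{\hat S_0}$ is the canonical section of $\mathcal O(\hat S_0)$, $\epsilon$ is small and $A$ is large.

The function $u_j+\rho$ descends to a $\theta_k$-psh function $\Psi_j$ near $S$, and $\Psi_j|_{S_0}\downarrow w$. Take $\Psi=\Psi_j$ with $j$ so large that $\Psi|_{S_0}\le1$.

By Lemma 5.2(a), $\Psi-2c\ell$ is quasi-psh. Hence $\Psi-c\ell$ is quasi-psh and equals $-\infty$ on $S'$. On $S_0$ it is $C\Omega$-psh with mean at most $C$, so it is uniformly bounded above there. Upper semicontinuity gives the required bound near $S$. ∎

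### 5.2. The Kähler–Einstein potentials

The class $[\theta_k]$ is big on every $X_t$ with $t\ne0$. Indeed, let $U\subset\Delta^*$ be the set where it is big. Proposition 3.1(2) shows that $U$ is nonempty. The same proposition, applied at a smooth fibre with a slightly smaller generic form, shows that $U$ is open. By (C), the volume is a positive constant on each component of $U$. Volume is upper semicontinuous in Kähler families, and positive volume implies bigness [Bo, §4]. So each component is closed, and $U=\Delta^*$.

By (C), we obtain a constant $v_k>0$ and a $\theta_k$-psh function $\Phi_k$ on $X\setminus S$ with
$$\mathrm{MA}(\Phi_k|_{X_t})=v_ke^{\Phi_k}\mu_t,\qquad \int_{X_t}e^{\Phi_k}\mu_t=1.$$
Here $\mathrm{MA}(u)=\langle(\theta_k+dd^cu)^n\rangle$ is the non-pluripolar product on $X_t$.

Since $|dt|$ is bounded, $\Omega^n|_{X_t}\le C\mu_t$. Work in ambient coordinate balls of fixed radius, and let $u$ be a local potential of $\Omega$. Apply the mean value inequality on the complex submanifold $X_t$ to the nonnegative psh function $e^{\Phi_k+u}$. By Lelong's monotonicity formula, its constant depends only on the radius and on $n$. We obtain $\Phi_k\le C$. So $\Phi_k$ extends to a $\theta_k$-psh function on $X$ with the same bound.

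The next proposition is the main estimate.

**Proposition 5.4.** *For every $N>0$,*
$$\sup_k\int_{S_0}e^{N(\varphi-\Phi_k)}\,\Omega^n<\infty.$$

*Proof.* Let $\delta>0$ be small, to be chosen independently of $k$. Fix $k$, take $\Psi,\psi$ from Lemma 5.3, and let $t\ne0$ be sufficiently small. Then
$$I_t:=\int_{X_t}e^{\Psi/2}\mu_t\le C\int_{X_t}e^{c\ell/2}\mu_t\le C.$$
For the last inequality, number the coordinates of a chart so that $z_1,\dots,z_d$ define components of $S'$. The integrand is then at most a constant times $\prod_{a=1}^d|z_a|^{c-2}$ times Lebesgue measure in $(z_1,\dots,z_d,w)$.

By [BEGZ, Theorem A], there is $\chi_t\in\mathrm{PSH}(X_t,\theta_k)$ with
$$\mathrm{MA}(\chi_t)=v_kI_t^{-1}e^{\Psi/2}\mu_t.$$
Normalize it as in Lemma 4.1, and put $u_t=(1-\delta)\Psi+\delta\chi_t$. Then
$$u_t-\Psi/2\le(\tfrac12-\delta)(c\ell+C)+\delta C(1-\ell)\le C,$$
provided $\delta$ is below a threshold depending only on $c$ and the constant of Lemma 4.1. Multilinearity of the non-pluripolar product gives
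$$\mathrm{MA}(u_t)\ge\delta^n\mathrm{MA}(\chi_t)\ge v_ke^{u_t-C_\delta}\mu_t.$$

Let $G=\{\Phi_k<u_t-C_\delta\}\subset X_t$. Since $\Phi_k|_{X_t}$ has full mass, the comparison principle [BEGZ, Corollary 2.3] gives
$$v_k\int_Ge^{u_t-C_\delta}\mu_t\le\int_G\mathrm{MA}(u_t)\le\int_G\mathrm{MA}(\Phi_k)=v_k\int_Ge^{\Phi_k}\mu_t.$$
So $G$ has measure zero, and $\Phi_k\ge u_t-C_\delta$ on $X_t$. The volume $v_k$, which may tend to zero with $k$, has cancelled.

Let $t\to0$ along a sequence for which $\chi_t\to\chi_0$ in $L^1_{\rm loc}(S_0^\circ)$ and almost everywhere. By upper semicontinuity of $\Phi_k$, almost everywhere on $S_0$,
$$\Phi_k\ge(1-\delta)\Psi+\delta\chi_0-C_\delta\ge\varphi+\delta\psi+\delta\chi_0-C_\delta.$$
For a fixed $\gamma>0$, the integrals of $e^{-\gamma\chi_0}$ and $e^{-\gamma\psi}$ are uniformly bounded, by Lemma 4.1 and the uniform Skoda estimate. Choose $\delta$ with $2N\delta\le\gamma$ and apply Cauchy–Schwarz. ∎

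### 5.3. Proof of Theorem 5.1

Let $\Phi=\lim_{j\to\infty}(\sup_{k\ge j}\Phi_k)^*$. Then $\Phi\ge\limsup\Phi_k$ everywhere. By Proposition 5.4 and Fatou's lemma, $e^{N(\varphi-\Phi)}$ is integrable on $S_0$ for every $N$. In particular $\Phi\not\equiv-\infty$, so $\Phi$ is $\theta$-psh on $X$.

Give $M=(m-1)K+L$ its smooth metric multiplied by $e^{-(m-1)\Phi}$. The curvature is
$$(m-1)(\theta+dd^c\Phi)+\theta_L/m\ge0.$$
Let $\mathcal I$ be the multiplier ideal.

Since $\varphi\le\ell$, we have $|s\sigma^{m-1}|^2\le e^{(m-1)\varphi}$. Choose $\lambda>0$ with $e^{-2\lambda\varphi}$ integrable, and put $m'=m-1+\lambda$. By Cauchy–Schwarz,
$$\int_{S_0}|s\sigma^{m-1}|^2e^{-m'\Phi}\,\Omega^n\le\int_{S_0}e^{m'(\varphi-\Phi)}e^{-\lambda\varphi}\,\Omega^n<\infty.$$

On a small polydisc where $S_0=\{z=0\}$, apply the Ohsawa–Takegoshi theorem with weight $|z|^{-2}(\log|z|)^{-2}$ [De2]. It extends $s\sigma^{m-1}$ to a holomorphic section $g$ with
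$$\int|g|^2|z|^{-2+2\eta}e^{-m'\Phi}<\infty\qquad\text{for all }\eta>0.$$
On polydiscs disjoint from $S_0$, take $g=0$. The local sections $\sigma g$ lie in $(K+M)\otimes\mathcal I$.

Two of these sections differ by $tu$ with $u$ holomorphic. Away from $S_0$, clearly $u\in\mathcal I$. Near $S_0$, the function $|u|^2|z|^{2\eta}e^{-m'\Phi}$ is integrable. With $b=(m-1)/m'<1$, Hölder's inequality gives, for small $\eta$,
$$\int|u|^2e^{-(m-1)\Phi}\le\Big(\int|u|^2|z|^{2\eta}e^{-m'\Phi}\Big)^{b}\Big(\int|u|^2|z|^{-2\eta b/(1-b)}\Big)^{1-b}<\infty.$$
So $u\in\mathcal I$ there too.

The $\sigma g$ therefore define a global section of $(K+M)\otimes\mathcal I/t\mathcal I$. By (F), it lifts to a section $\tilde s$ of $mK+L$, which has the required restrictions. ∎

## 6. Proofs of the main theorems

**Proof of Theorem 1.** First assume the setting of §§3–5. The sheaf $\mathcal F=f_*\mathcal O(mK+L)$ is torsion free, hence locally free. Its fibre at each $t$ injects into $H^0(X_t,(mK+L)|_{X_t})$.

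Apply Theorem 5.1 to a basis of sections on each $S_i$ in turn. Each extension vanishes on the other components, so the restrictions to $S$ of all these extensions are linearly independent. Therefore
$$\sum_iP_m(S_i,L)\le\operatorname{rank}\mathcal F\le P_m(X_t,L)\qquad(t\ne0).$$
Applying the first inequality at a smooth fibre shows that the second is an equality for every $t\ne0$.

In general, shrink $\Delta$ and choose a Kähler resolution $X'\to X$ with snc special fibre, smooth over $\Delta^*$. We may assume that $X'_t$ is a resolution of $X_t$ for $t\ne0$. Semistable reduction [KKMS] consists of a finite base change, normalization and a projective toroidal modification. After shrinking, it gives a Kähler family as in §§3–5 with the same smooth fibres. None of these choices depends on $m$.

Each $Z_i$ is dominated generically finitely by a component of the new special fibre, and distinct $Z_i$ give distinct components. Pullback of twisted pluricanonical forms under a dominant generically finite map is injective. The inequality follows. ∎

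**Proof of Theorem 2.** Theorem 1 gives $P_m(X_0,L)\le P_m(X_t,L)$.

For the converse, let $\mathcal G=f_*(\omega_X^{[m]}\otimes L)$, where $[m]$ denotes the reflexive power. This locally free sheaf contains the direct image of $mK_{X'}+L$. By the equality in the previous proof, its rank is at least $P_m(X_t,L)$ for small $t\ne0$.

The space $X$ is smooth along the smooth locus of the normal fibre $X_0$. A section of $\omega_X^{[m]}\otimes L$ vanishing on that locus is divisible by $t$, by reflexivity. Hence $\mathcal G/t\mathcal G$ injects into $H^0(X_0,\omega_{X_0}^{[m]}\otimes L)$. This space has dimension $P_m(X_0,L)$, because $X_0$ has canonical singularities. ∎
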